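\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bbH}{\mathbb H}
\newcommand{\iu}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\sy}{\mathsf y}
\newcommand{\sm}{\mathsf m}
\newcommand{\bfeta}{\boldsymbol\eta}

\title{The Critical Window of the Mobility Edge for L\'evy Matrices}
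\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $N\times N$ L\'evy matrices with tail index $\alpha<1$, Aggarwal, Bordenave, and Lopatto related localization at a fixed energy $E$, in the limit $N\to\infty$, to the sign of an explicit function $\lambda(E,\alpha)-1$. We resolve this transition at finite $N$. For every $\alpha\in(0,1)$ we prove the following.
\begin{enumerate}
\item A typical eigenvector with eigenvalue near $E$ is carried by $1+N/\Lambda(E)$ coordinates, up to constant factors, where $\Lambda(E)$ is explicit. The constants are uniform in $N$ and in bounded $E$, so $E$ may approach the mobility edge at any rate.
\item Complete localization persists into the phase $\lambda>1$. It is lost at $\lambda(E,\alpha)=1+\pi^2\kappa(E)(\log N)^{-2}$, with $\kappa$ explicit, across a window in $\lambda$ whose width is exactly of order $(\log N)^{-3}$.
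\end{enumerate}
The proofs work with the finite matrix down to the scale of the eigenvalue spacing, and do not pass to the limiting tree.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

A L\'evy matrix is a real symmetric $N\times N$ matrix whose upper triangular entries are independent and have tails of order $t^{-\alpha}$. Cizeau and Bouchaud \cite{CB} proposed it as a mean-field model with an Anderson transition. For $\alpha\in(0,1)$, a \emph{mobility edge} should separate delocalized eigenvectors at small energy from localized ones at large energy. Tarquini, Biroli, and Tarzia \cite{TBT} derived an explicit equation $\lambda(E,\alpha)=1$ for its position.

Aggarwal, Bordenave, and Lopatto \cite{ABL} made this equation rigorous. They proved delocalization at each fixed $E$ with $\lambda(E,\alpha)>1$, and localization at each fixed $E$ in an unbounded component of $\{\lambda<1\}$. They also showed that the equation has only one positive solution when $\alpha$ is close to $0$ or $1$. In their theorem $N$ tends to infinity first, and the eigenvectors are averaged over a spectral interval that does not depend on $N$.

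Such a statement does not say where, or how abruptly, the eigenvectors of a given large matrix change their character. The simulations of \cite{TBT} show that the difference is substantial: the apparent transition lies well inside $\{\lambda>1\}$ and drifts very slowly with $N$. That work attributed the effect to a crossover size which diverges at the edge, and asked for an analytic determination of it. In this paper we identify the crossover size up to a constant factor, and with it the position and width of the transition at finite $N$.

\subsection{Results and Proof Ideas}

We describe the results informally here; precise statements are in Section \ref{s:results}. The number $\lambda(E,\alpha)$ is the value at $s=1$ of an eigenvalue $\lambda(E,s,\alpha)$ of a transfer operator. Let $\lambda_k(E)$ be its continuation to $s=1+2\iu k$, let $k(E)$ be the least $k\ge0$ with $\lambda_k(E)\le1$, and put $\Lambda(E)=e^{\pi/k(E)}$. Write $\lambda_k=\lambda-\kappa k^2+O(k^4)$.
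\begin{enumerate}
\item \emph{Size of eigenvectors}: All but a small fraction of the eigenvectors near $E$ occupy a number of coordinates comparable to $1+N/\Lambda(E)$, uniformly in $N$ and $E$.
\item \emph{Critical window}: Define $x$ by
\[
\lambda(E,\alpha)=1+\frac{\pi^2\kappa}{(\log N)^2}+\frac{2\pi^2\kappa\,x}{(\log N)^3}.
\]
Typical eigenvectors are completely localized if $x$ stays bounded above, and all of their entries tend to zero if $x\to\infty$. In the window they occupy about $1+e^x$ coordinates.
\end{enumerate}

Let $G$ be the resolvent at $E+\iu\eta$, and let $\cJ$ be the typical size of $\Im G_{jj}$. The core of the argument is the relation $\eta+\cJ\asymp\eta+1/\Lambda$ for $\eta$ as small as $1/N$. The reason for it is as follows. Under the Schur complement formula, $\log(|G_{jj}|/\Im G_{jj})$ evolves like a branching random walk, until it reaches the level $L=-\log(\eta+\cJ)$, where nonlinear effects absorb it. On an interval of length $L$ this walk has growth rate $\lambda_{\pi/L}$, which equals $1$ when $e^L=\Lambda$. Changing $L$ by a constant changes the rate by $L^{-3}$. Hence paths of length $(\log N)^3$ matter, and these are far beyond the range of the local approximation by a tree.

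\subsubsection{Localization}
We test the Schur complement formula against a truncated eigenfunction of the transfer operator. The function is chosen so that subharmonicity and concavity give every nonlinear term a favorable sign. This needs a local law with overwhelming probability, which we do not have at $\eta\asymp1/N$. To obtain one, we increase $\eta$ on a sparse random set of indices, called \emph{leads}, and show afterwards that the eigenvectors do not feel them.

\subsubsection{Delocalization}
Starting from one index, move repeatedly to the neighbor that contributes most to the imaginary part of the self-energy. This rule produces a single path. If $\cJ\ll1/\Lambda$, a change of measure shows that the expected number of paths obeying the rule is large, which is impossible. The computation requires typical off-diagonal entries of $G$ to be $O(\cJ)$. The Ward identity alone gives $O(\cJ^{1/2})$; we gain the missing factor by applying it to a resonant row.

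\subsection{Notation}

Throughout, $\alpha\in(0,1)$, $a=\alpha/2$, and $E\in[-B,B]$ for an arbitrary fixed $B$. Constants $c,C>0$ may depend on $\alpha$, $B$, and the entry law, and may change from line to line; $N$ is large. We write $x\asymp x'$ if $c\le x/x'\le C$. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-r})$ for every $r$. We let $\bbH$ be the upper half plane, use principal powers, and set
\[
\sigma(g)=\frac{\Im g}{|g|},\qquad \langle x_j\rangle=\frac1N\sum_jx_j,\qquad \nu(d\xi)=a\xi^{-1-a}\one_{\xi>0}\,d\xi .
\]

\section{Results}\label{s:results}

\subsection{L\'evy Matrices and the Correlation Volume}

\begin{definition}\label{d:levy}
Let $f$ be a bounded, even probability density with $f(x)=\frac\alpha2|x|^{-1-\alpha}(1+O(|x|^{-\delta_0}))$ as $|x|\to\infty$, for some $\delta_0>0$. A \emph{L\'evy matrix} is a symmetric $N\times N$ matrix $H$ such that the variables $N^{1/\alpha}H_{ij}$, $i\le j$, are independent with density $f$. We denote its eigenvalues by $E_i$ and its unit eigenvectors by $u_i$.
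\end{definition}

Suitably scaled symmetric stable, Student, and Pareto laws are examples. Let $\mathbb S=\{re^{\iu\theta}:r\ge0,\ |\theta|\le\pi a/2\}$. For $s\in(0,1]$, $z\in\overline\bbH$, and $x\in\mathbb S$, with $x\neq0$ if $z$ is real, set
\[
\varphi_s(z,x)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}\exp\big(\iu tz-\Gamma(1-a)t^ax\big)\,dt .
\]
There is a continuous function $y:\overline\bbH\to\mathbb S$ such that $y(z)=\varphi_a(z,y(z))$ on $\bbH$; see \cite{BAG,BDG} and \cite[Section 2.2]{ABL}. This is the only result on L\'evy matrices that our proofs import. By Lemma \ref{l:y} below, $y$ does not vanish.

\begin{definition}\label{d:Lambda}
Let $\ell=\ell(E)=\pi^{-1}\Gamma(\alpha)\varphi_\alpha(E,y(E))$. For $k\ge0$, define
\[
\lambda_k(E)=a\,\big|\Gamma(\tfrac12-a+\iu k)\big|^2\Big(\sin(\pi a)\Re\ell+\sqrt{\cosh^2(\pi k)|\ell|^2-\sin^2(\pi a)(\Im\ell)^2}\Big).
\]
This tends to $0$ as $k\to\infty$, by Stirling's formula. Put $\kappa(E)=-\frac12\partial_k^2\lambda_k(E)|_{k=0}$ and
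\[
k(E)=\min\{k\ge0:\lambda_k(E)\le1\},\qquad \Lambda(E)=e^{\pi/k(E)},\qquad n_N(E)=1+\frac N{\Lambda(E)}.
\]
We call $\Lambda(E)\in(1,\infty]$ the \emph{correlation volume}.
\end{definition}

The number $\lambda_0(E)$ is the function $\lambda(E,\alpha)$ of \cite{ABL}. Thus $\Lambda(E)=\infty$ exactly when $\lambda(E,\alpha)\le1$. We will see that $\kappa(E)\asymp1$.

\subsection{Results for Eigenvectors}

For a unit vector $u$ and $\theta\in(0,1)$, let $\cS_\theta(u)$ be the least cardinality of a set $J$ with $\sum_{j\in J}u(j)^2\ge\theta$. Complete localization means that $\cS_\theta(u)$ is bounded for each $\theta$.

\begin{thm}\label{t:main}
Fix $\alpha\in(0,1)$, $B>0$, and $\eps\in(0,1/2)$. There is a constant $K$ such that the following holds for every $N\ge K$ and every interval $I\subset[-B,B]$ with $N|I|\ge\inf_In_N$. The expected number of eigenvalues $E_i\in I$ that violate
\[
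K^{-1}n_N(E_i)\le\cS_\eps(u_i)\le\cS_{1-\eps}(u_i)\le Kn_N(E_i)
\]
is at most $\eps N|I|$. Moreover, if $|I|\ge N^{-c}$, then $I$ contains at least $cN|I|$ eigenvalues with overwhelming probability, where $c>0$ does not depend on $\eps$.
\end{thm}

To describe the transition, define $x_N(E)$ by
\begin{equation}\label{e:x}
\lambda(E,\alpha)=1+\frac{\pi^2\kappa(E)}{(\log N)^2}\Big(1+\frac{2x_N(E)}{\log N}\Big).
\end{equation}

\begin{cor}\label{c:window}
Let $I_N\subset[-B,B]$ be intervals with $|I_N|\ge N^{-c}$. Choose $i$ uniformly among the indices with $E_i\in I_N$, and fix $\theta\in(0,1)$.
\begin{enumerate}
\item If $\sup_N\sup_{I_N}x_N<\infty$, then $\cS_\theta(u_i)$ is tight.
\item If $\inf_{I_N}x_N\to\infty$, then $\|u_i\|_\infty\to0$ in probability.
\item If $|x_N|\le\sqrt{\log N}$ on $I_N$, then $\log\cS_\theta(u_i)-\max\{x_N(E_i),0\}$ is tight.
\end{enumerate}
\end{cor}

\begin{rem}
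Suppose that $\lambda(E_{\rm mob},\alpha)=1$ and that $\lambda'=\partial_E\lambda(E_{\rm mob},\alpha)$ is negative. With $A_*=\pi^2\kappa(E_{\rm mob})/|\lambda'|$, the corollary says that the eigenvectors at
\[
E=E_{\rm mob}-\frac{A_*}{(\log N)^2}-\frac{2A_*x}{(\log N)^3}
\]
occupy about $1+e^x$ coordinates. Further inside, Theorem \ref{t:main} produces every fractal dimension. If $\lambda-1=\pi^2\kappa\,(b\log N)^{-2}$ with $b\in(0,1)$, then the eigenvectors occupy about $N^{1-b}$ coordinates.
\end{rem}

\subsection{Relation to Previous Work}

For $\alpha<1$, partial localization at large energy (when $\alpha<2/3$) and partial delocalization at small energy were proved in \cite{BG1,BG2}. Complete delocalization and GOE statistics at small energy were proved in \cite{ALY}. The closest result is that of \cite{ABL} recalled above; a mobility edge on random regular graphs of large degree has since been established in \cite{LL}. These works keep the energy at a fixed distance from the transition. Theorem \ref{t:main} removes this restriction. It also concerns individual eigenvectors, and it covers all of $\{\lambda\le1\}$.

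The formula $\Lambda=e^{\pi/k}$ is the analogue of a physics prediction for the Bethe lattice and for random regular graphs \cite{Z,MF,TM}; see \cite{RTV} for recent heuristics on finite-size effects there. The mechanism that turns a complex exponent into a $(\log N)^{-2}$ shift is that of Brunet and Derrida \cite{BD}. Sine-shaped test functions and the time scale $L^3$ appear in its rigorous treatment for killed branching walks \cite{BBS,BGo}. We borrow four further ideas. The reduction of the transfer operator to a $2\times2$ matrix is from \cite{TBT,ABL}, and the replacement of a complex self-energy by a real Cauchy variable goes back to \cite{MD}. Our use of resonances is inspired by \cite{AW}, and our concentration argument is in the style of \cite{Ch}.

Three limitations should be stated. Our entry laws form a smaller class than those of \cite{ABL}, since we need a rate in the tail asymptotics. The theorem allows a small fraction of exceptional eigenvectors. Finally, we do not study the number or the multiplicity of the zeros of $\lambda-1$; Theorem \ref{t:main} and Corollary \ref{c:window} hold regardless of them.

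\section{Proof Outline}\label{s:outline}

We state the main resolvent estimates in Section \ref{s:est}, and deduce the results from them in Section \ref{s:conc}.

\subsection{Resolvent Estimates}\label{s:est}

The first lemma is proved in Section \ref{s:eigen}.

\begin{lem}\label{l:lambda}
There is $k_0>0$ such that, for $k\le k_0$, the function $\lambda_k(E)\asymp1$ is uniformly Lipschitz in $E$, and $\partial\lambda_k/\partial(k^2)=-\kappa(E)+O(k^2)\asymp-1$.
\end{lem}

From now on we replace $k(E)$ by $\min\{k(E),k_0\}$. This increases $\Lambda$ by at most a constant factor. By the lemma, $k(E)^2$ is then Lipschitz, and hence so is $1/\Lambda(E)$.

\begin{definition}\label{d:open}
Let $z=E+\iu\eta$, $\vartheta=a/80$, $\eta'=N^{-9/10+\vartheta}$, and $\mathfrak p=N^{-1/10}$. Given a set $\cM$ of leads, put
\[
\eta_j=\eta+\eta'\one_{j\in\cM},\qquad\bfeta=\operatorname{diag}(\eta_j),\qquad G=(H-E-\iu\bfeta)^{-1}.
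\]
In the \emph{closed} case, $\eta\in[N^{-1},1]$ and $\cM=\emptyset$. In the \emph{open} case, $\eta\in[N^{-1},N^{-19/20}]$, and each index belongs to $\cM$ with probability $\mathfrak p$, independently of everything else. We write $\tilde G_j$ for the entry $G_{jj}$ computed with the leads $\cM\setminus\{j\}$.
\end{definition}

Let $A=G^{(1)}$ be the resolvent with the first row and column removed, and let $h=(H_{1j})_{j\ge2}$. The Schur complement formulas and the Ward identity read
\begin{gather}
G_{11}=-\frac1W,\quad W=E+\iu\eta_1-H_{11}+h^{\mathsf T}Ah,\qquad G_{jj}-A_{jj}=\frac{G_{1j}^2}{G_{11}}=-\frac{(Ah)_j^2}{W},\label{e:schur}\\
\Im G_{jj}=\sum_l\eta_l|G_{jl}|^2.\label{e:ward}
\end{gather}
The next three statements are proved in Sections \ref{s:local}, \ref{s:loc}, and \ref{s:deloc}, respectively.

\begin{lem}\label{l:count}
For $\eta\in[N^{-1},1]$, the number $\mathcal N$ of eigenvalues in $[E-\eta,E+\eta]$ satisfies $\E\mathcal N^2\le C(N\eta)^2$. The last assertion of Theorem \ref{t:main} holds.
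\end{lem}

\begin{prop}\label{p:loc}
Let $s=1-a/2$. There is $\eta_0>0$ such that the following holds if $N^{-1}+\Lambda(E)^{-1}\le\eta\le\eta_0$. Take the open case if $\eta\le N^{-19/20}$, and the closed case otherwise. Then $\E(\Im\tilde G_1)^s\le C\eta^{1-s}$.
\end{prop}

\begin{prop}\label{p:deloc}
In the closed case, if $\Lambda=\Lambda(E)<\infty$ and $t\in(0,1)$, then
\[
\E\big[\Im G_{11};\ \Im G_{11}\ge\Lambda/t\big]\le Ct^c+C(N\eta)^{-2}.
\]
\end{prop}

\subsection{Conclusion}\label{s:conc}

\begin{proof}[Proof of Theorem \ref{t:main}]
The function $\eta(E)=n_N(E)/N$ is Lipschitz, so $\sup_I\eta\le C|I|$. We can therefore cover $I$ by intervals $[E-c\eta(E),E+c\eta(E)]$ with $\sum\eta(E)\le C|I|$, and also by $CN|I|$ intervals $[E-N^{-1},E+N^{-1}]$. On each of these intervals $n_N\asymp n$, where $n=n_N(E)$. Given $\eps'>0$, it suffices to find $K$ such that, for $N\ge K$,
\begin{align}
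\E\#\{i:|E_i-E|\le n/N,\ \cS_{1-\eps}(u_i)>Kn\}&\le\eps'n,\label{e:goalU}\\
\E\#\{i:|E_i-E|\le1/N,\ \cS_\eps(u_i)<n/K\}&\le\eps'.\label{e:goalL}
\end{align}

For \eqref{e:goalU}, take $\eta=n/N$. We may assume $\eta\le\eta_0$, since $\cS_\theta\le N$. Adopt the setting of Proposition \ref{p:loc}, and let $\Pi$ be the spectral projection of $H$ on $[E-\eta,E+\eta]$. For a real unit vector $u$ in its range, put $\mathsf w=\sum_l\eta_lu(l)^2\ge\eta$. Use the identity $u=G(H-E-\iu\bfeta)u$ with the leads $\cM\setminus\{j\}$. The Cauchy--Schwarz inequality and \eqref{e:ward} give
\[
u(j)^2\le(\eta+\mathsf w)\Im\tilde G_j\le2\mathsf w\Im\tilde G_j,\qquad\text{so}\qquad\mathsf w\le\eta+2\mathsf w\sum_{j\in\cM}\eta'\Im\tilde G_j .
\]
Since $\tilde G_j$ is independent of $\{j\in\cM\}$, the $s$-th moment of the last sum is at most
\[
CN\mathfrak p(\eta')^s\eta^{1-s}=CN^\vartheta(\eta/\eta')^{a/2}\le CN^{-\vartheta}.
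\]
Thus, with probability $1-CN^{-\vartheta}$, we have $\mathsf w\le2\eta$ for all such $u$, and so $\Pi_{jj}\le4\eta\Im\tilde G_j$ for all $j$. In the closed case this always holds. By Proposition \ref{p:loc} again, $\sum_j\Pi_{jj}^s\le Tn$ outside an event of probability $C/T+CN^{-\vartheta}$. By Lemma \ref{l:count}, that event contributes at most $\eps'n/2$ to \eqref{e:goalU} if $T$ and $N$ are large. Outside it, the set $\{j:\Pi_{jj}>t\}$ has at most $Tt^{-s}n$ elements, and the other $\Pi_{jj}$ sum to at most $Tt^{1-s}n$. So at most $\eps^{-1}Tt^{1-s}n$ of the eigenvectors have $\cS_{1-\eps}>Tt^{-s}n$. Taking $t$ small proves \eqref{e:goalU}.

For \eqref{e:goalL}, we may assume $n>K\ge2$, so that $n\le2N/\Lambda$. Take the closed case with $\eta=T/N$; then $\Pi_{jj}\le2\eta\Im G_{jj}$. If $\cS_\eps(u_i)<n/K$, the coordinates with $u_i(j)^2\ge\eps K/(2n)$ carry mass at least $\eps/2$. At these coordinates $\Im G_{jj}\ge\Lambda/t$, where $t=8T/(\eps K)$. By Proposition \ref{p:deloc}, the left side of \eqref{e:goalL} is at most $C\eps^{-1}T(t^c+T^{-2})$. Choose $T$ large, and then $K$.
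\end{proof}

\begin{proof}[Proof of Corollary \ref{c:window}]
By Theorem \ref{t:main}, $\log\cS_\theta(u_i)-\log n_N(E_i)$ is tight. By Lemma \ref{l:lambda}, if $0<k(E)<k_0$ then $\lambda(E,\alpha)-1=\kappa k(E)^2(1+O(k(E)^2))$. Comparing with \eqref{e:x} gives
\[
\log(N/\Lambda)=x_N+O\big((1+x_N^2)/\log N\big)\qquad\text{for }|x_N|\le\sqrt{\log N}.
\]
The same comparison shows that $N/\Lambda$ is bounded when $x_N$ is bounded above, and diverges when $x_N\to\infty$. It remains to note that $\cS_\theta(u)\ge2$ implies $\|u\|_\infty^2<\theta$.
\end{proof}

\section{Miscellaneous Preliminaries}

Section \ref{s:y} concerns the function $y$. Section \ref{s:row} studies one row added to a fixed matrix, and Section \ref{s:local} proves a local law.

\subsection{The Function $y(z)$}\label{s:y}

\begin{lem}\label{l:y}
On compact subsets of $\overline\bbH$, the function $y$ is Lipschitz and $|y|\asymp1$. For $x,x'\in\mathbb S\setminus\{0\}$,
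\begin{equation}\label{e:mono}
\Re\big[\overline{(x-x')}\,(\varphi_a(z,x)-\varphi_a(z,x'))\big]\le0.
\end{equation}
There is a real random variable $X_E$, with a bounded positive density, such that $\E e^{\iu tX_E}=\exp(\iu tE-\Gamma(1-a)t^ay(E))$ for $t\ge0$. The numbers
\[
a_\mp=\E[|X_E|^{-a};\pm X_E>0],\qquad p_\pm=\E[|X_E|^{-\alpha};\pm X_E>0]
\]
are Lipschitz in $E$ and comparable to $1$, and
\begin{equation}\label{e:p}
y(E)=(-\iu)^aa_++\iu^aa_-,\qquad\varphi_\alpha(E,y(E))=\iu^\alpha p_++(-\iu)^\alpha p_-.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathsf S>0$ have Laplace transform $\exp(-\Gamma(1-a)t^a)$. Then $\varphi_s(z,x)=\E(-\iu z+x^{1/a}\mathsf S)^{-s}$. For $s<1$, it follows that $\Re\varphi_s\ge c\,\E(|z|+|x|^{1/a}\mathsf S)^{-s}$. Hence $|y|\asymp1$, and the equation for $y$ extends to $\overline\bbH$. Since $\partial_x\varphi_a$ is a negative multiple of $\varphi_\alpha$, we also get \eqref{e:mono}. The functions $\varphi_s$ are Lipschitz on $\{|x|\ge c\}$, so \eqref{e:mono} yields
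\[
|y(z)-y(z')|\le|\varphi_a(z,y(z'))-\varphi_a(z',y(z'))|\le C|z-z'|.
\]
Define $a_\pm\ge0$ by the first identity in \eqref{e:p}, and set $X_E=E+a_+^{1/a}\mathsf S-a_-^{1/a}\mathsf S'$ with $\mathsf S'$ an independent copy of $\mathsf S$. Then $\E(-\iu X_E)^{-s}=\varphi_s(E,y(E))$ for $s<1$, which gives the remaining identities. If one of $a_\pm$ is positive, then $X_E$ is unbounded in the corresponding direction, so the other is positive too. The other claims follow.
\end{proof}

\subsection{Adding One Row}\label{s:row}

Let $h_j$ be independent copies of $H_{12}$. Let $\hat h_j$ be the least number of the form $2^iC_0N^{-1/\alpha}$, $i\ge0$, that is at least $|h_j|$, where $C_0$ is a large constant. Let $\cF$ be the $\sigma$-algebra generated by the $\hat h_j$. Given $\cF$, the density of $h_j$ is at most $C$ times the centered Gaussian density of variance $\hat h_j^2$. Definition \ref{d:levy} also gives, for $u>0$,
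\begin{gather}
c\min\{1,N^{-1}u^{-\alpha}\}\le\P(|h_j|\ge u)\le\P(\hat h_j\ge u)\le\frac{C}{Nu^\alpha},\qquad\E[\hat h_j;\hat h_j\le u]\le\frac{Cu^{1-\alpha}}N,\label{e:tail}\\
N\P(h_j^2\in d\xi)\le C\nu(d\xi),\qquad N\P(h_j^2\in d\xi)=(1+O(N^{-c}))\nu(d\xi)\ \text{ for }\xi\ge N^{-2}.\label{e:nu}
\end{gather}
By truncation, for any $r_j\ge0$,
\begin{equation}\label{e:sum}
\P\Big(\sum_j\hat h_jr_j\ge u\Big)\le Cu^{-\alpha}\langle r_j^\alpha\rangle.
\end{equation}

\begin{definition}
An \emph{environment} is a complex symmetric matrix $A$ of dimension at most $N$, with $\Im A\ge0$, whose diagonal entries $A_j$ lie in $\bbH$ and satisfy $|A_j|\le N$. Put
\[
\sy=\langle(-\iu A_j)^a\rangle\in\mathbb S,\qquad\sm=\langle|A_j|^a\rangle\asymp|\sy|,\qquad\cJ=\langle(\Im A_j)^a\rangle^{1/a}.
\]
The \emph{weight} of an index $j$ is $|A_j|^a/N$, which is at most $N^{-1/2}$. We call $A$ \emph{$\zeta$-flat} if $N^{-1}\sum_l|A_{jl}|\le\zeta(\Im A_j)^{1/2}$ for every $j$. We call it \emph{$\omega$-regular} if $\sm\ge c_0$ and it is $\zeta$-flat for some $\zeta$ with $\zeta\cJ^a\le\omega\sm$.
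\end{definition}

Here $c_0>0$ is any fixed constant, on which other constants may depend. Since $\cJ^a\le\sm$, the last condition holds if $\zeta\le\omega$. We write
\[
\sigma_j=\sigma(A_j),\quad\hat x_j=\hat h_j|A_j|^{1/2},\quad\hat Y=\Big(\sum_j\hat h_j\sqrt{\Im A_j}\Big)^2,\quad\mathsf O=|H_{11}|+\sum_{j\ne l}\hat h_j\hat h_l|A_{jl}|.
\]
Then $h^{\mathsf T}(\Im A)h\le\hat Y$. By \eqref{e:sum} and \eqref{e:tail},
\begin{gather}
\P(\hat Y\ge u\cJ)\le Cu^{-a},\qquad\P\Big(\sum_j\hat x_j\ge u\Big)\le C\sm u^{-\alpha},\label{e:up}\\
\sum_j\P(h_j^2\Im A_j\ge u\cJ)\ge c\min\{u^{-a},N^{1-\alpha}\}\qquad\text{if }\cJ\ge N^{-1}.\label{e:low}
\end{gather}

The model has no diagonal disorder of order one. The next lemma replaces the usual Wegner estimate.

\begin{lem}\label{l:wegner}
Let $A$ be $\omega$-regular, with $\omega$ sufficiently small. There is an $\cF$-measurable $D\ge1$, with $\E[D^r\mid h_j]\le C_r$ for all $j$ and $r$, such that the following holds. Let $W=w+h^{\mathsf T}Ah$ with $w\in\bbH$. For every $j$, $r\in(0,\infty]$, and $s\in[1/2,1)$,
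\begin{gather}
\E\big[\Im(-1/W)\one_{\Im W\le r}\mid\cF\big]\le D(1+\hat h_j^2\Im A_j/r)^{-1/4},\label{e:w1}\\
\E\big[|W|^{-s}\mid\cF\big]\le C_sD(1+\hat x_j)^{a-1},\qquad\P(|W|\le r\mid\cF)\le4Dr.\label{e:w2}
\end{gather}
\end{lem}

\begin{proof}
The indices with $|A_j|^a\le c_0/4$ have total weight at most $\sm/4$. Those with $\zeta\sigma_j^{1/2}\ge\omega^{1/2}$ have weight at most $\omega^{1/2}\sm$. So there are $\theta\in\{\pi/4,3\pi/4\}$ and a set $J$ of weight at least $\sm/4$ on which
\[
|A_j|\ge c,\qquad N^{-1}\sum_l|A_{jl}|\le\omega^{1/2}|A_j|^{1/2},\qquad\Re(e^{-\iu\theta}A_j)\ge|A_j|/2.
\]
Let $q=\lceil4/a\rceil$, and call distinct $j,l\in J$ compatible if $|A_{jl}|\le|A_jA_l|^{1/2}/(4q)$. By Markov's inequality, the indices incompatible with a given one have weight at most $C\omega^{1/2}$.

Let $t_*$ be the maximum of $\min_{l\in T}\hat x_l$ over sets $T$ of $q$ pairwise compatible indices. To bound it, remove any prescribed index from $J$, and split the rest into $q$ parts of weight at least $c$. From each part in turn, choose the index maximizing $\hat x_l$ among those compatible with the earlier choices. By \eqref{e:tail}, the least chosen value is below $t$ with probability at most $q\exp(-c\min\{t^{-\alpha},N^{1/2}\})$. It is always at least $cN^{-1/\alpha}$. Hence $D=C(1+t_*^{-2})$ has the stated moments.

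Let $T$ be an optimal set. Condition on $\cF$ and on the $h_l$ with $l\notin T\cup\{j\}$. In the expectation of a nonnegative function, we may replace the remaining $h_l$ by Gaussians of variance $\hat h_l^2$, at the cost of a constant factor. Let $\hat A=(\hat h_l\hat h_{l'}A_{ll'})$ on these indices, and let $\mathsf B=1+2r^{-1}\Im\hat A-2\iu t\hat A$. The Gaussian expectation satisfies
\[
\big|\E e^{\iu tW-\Im W/r}\big|\le|\det\mathsf B|^{-1/2}\qquad(t\ge0).
\]
Indeed, the remaining factor in the Gaussian integral is $e^{\iu tw-\Im w/r-\mathsf b/2}$. Here $\mathsf b$ is a Schur complement in a matrix with nonnegative Hermitian part, so $\Re\mathsf b\ge0$.

Similarly, the Schur complements in $\mathsf B$ have Hermitian part at least $1$, so $|\det\mathsf B|$ dominates the modulus of every principal minor. For unit vectors $v$ supported on $T$, compatibility gives $|v^*\hat Av|\ge t_*^2/4$, whence $|v^*\mathsf Bv|\ge\max\{1,tt_*^2/2\}$. A geometric mean of the minors on $\{j\}$ and on $T$ now gives
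\[
|\det\mathsf B|^{-1/2}\le\max\{1+\hat h_j^2\Im A_j/r,\ t\hat x_j^2\}^{-(1-a)/2}\max\{1,tt_*^2/2\}^{-2}.
\]
Insert this into $\Im(-1/W)=\Re\int_0^\infty e^{\iu tW}dt$ and into $|W|^{-s}\le C\Re\int_0^\infty t^{s-1}e^{\iu tW}dt$. This proves the two bounds on expectations. The last bound follows from \eqref{e:w1}, without the indicator, applied to $W+\iu r$.
\end{proof}

\begin{lem}\label{l:row}
Let $\omega\ge N^{-1}$ be small, and let $A$ be $\zeta$-flat with $\sm\le C$ and $\zeta\cJ^a\le C\omega$. Then $\P(\mathsf O\ge\omega^{1/2})\le C\omega^c$. If $A$ is $\omega$-regular, $z\in\bbH$, and $W=z-H_{11}+h^{\mathsf T}Ah$, then for $s\in\{a,\alpha\}$,
\begin{equation}\label{e:row}
\E(-\iu W)^{-s}=\varphi_s(z,\sy)+O(\omega^c).
\end{equation}
The same holds with $H_{11}$ omitted. It holds for $s=1$ if $\Im z\ge\omega^{c_1}$, where $c_1>0$ is a small constant.
\end{lem}

\begin{proof}
With probability $1-C\omega^{\alpha/8}$, every $\hat h_j$ is at most $\omega^{-1/8}(1+|A_j|)^{-1/2}$. By \eqref{e:tail}, the mean of the double sum in $\mathsf O$ on this event is at most
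\[
C\omega^{-1/4}N^{-2}\sum_{j,l}(1+|A_j|)^{a-1/2}|A_{jl}|\le C\omega^{-1/4}\zeta\cJ^a\le C\omega^{3/4}.
\]
With \eqref{e:tail} for $H_{11}$, this proves the first claim. Suppose $\Im z\ge\omega^{c_1}$. By the first claim, we may replace $W$ by $z+\sum_jh_j^2A_j$. The left side of \eqref{e:row} then becomes $\Gamma(s)^{-1}\int_0^\infty t^{s-1}e^{\iu tz}\prod_j\E e^{\iu th_j^2A_j}\,dt$. The range $t\ge\omega^{-2c_1}$ is negligible. For smaller $t$, \eqref{e:nu} gives
\[
\E e^{\iu th_j^2A_j}=1-N^{-1}\Gamma(1-a)(-\iu tA_j)^a+O(N^{-1-c}|tA_j|^a),
\]
and \eqref{e:row} follows. For general $z$ and $s<1$, adding $\iu\omega^{c_1}$ to $z$ changes both sides by $O(\omega^c)$, by \eqref{e:w2}.
\end{proof}

\subsection{A Local Law}\label{s:local}

We return to Definition \ref{d:open}, with $A=G^{(1)}$. In the closed case \eqref{e:ward} gives $|\partial_\eta G_{jj}|\le\Im G_{jj}/\eta$. So if $\eta$ is multiplied by $T\ge1$, both $|G_{jj}|$ and $\Im G_{jj}$ change by a factor of at most $T$, and
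\begin{equation}\label{e:compare}
|G_{jj}(E+\iu T\eta)-G_{jj}(E+\iu\eta)|\le T\Im G_{jj}(E+\iu\eta).
\end{equation}

\begin{prop}\label{p:local}
Let $\omega=(N\eta)^{-1/2}$ in the closed case and $\omega=N^{-\vartheta/5}$ in the open case.
\begin{enumerate}
\item Both $G$ and $A$ are $\omega$-flat, always in the closed case, and with overwhelming probability in the open case.
\item For each integer $r\ge1$ we have $\E|\sy(A)-y(z)|^{2r}\le C_r\omega^{cr}$, and likewise for $\sy(G)$.
\end{enumerate}
\end{prop}

In the closed case the first part follows from \eqref{e:ward}. We next deduce the second part from the first, then prove Lemma \ref{l:count} using only the closed case, and finally prove the first part in the open case.

\begin{proof}[Proof of Proposition \ref{p:local}(2), given (1)]
By the comparison above, we may assume that $\omega$ is small. All variables below are $O(N)$, so we may ignore the event that flatness fails. Write $y=y(z)$, $Z=\sy(G)-y$, and $Z'=\sy(A)-y$. By \eqref{e:schur}, flatness of $G$, and Jensen's inequality, $|Z-Z'|\le C\omega^\alpha$. Let $v=\E[(-\iu W)^{-a}\mid A]\in\mathbb S$. We claim that
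\begin{equation}\label{e:drift}
\Re\big[\bar Z'(v-y)\big]\le(1-c)|Z'|^2+C\omega^c.
\end{equation}
Suppose first that $\sm(A)\le c_0$. By \eqref{e:up} and Lemma \ref{l:row}, $|W|\le C$ with conditional probability at least $1/2$, so $|v|\ge c$. Also $\Re(\bar yv)\ge\cos(\pi a)|y||v|$. Thus for small $c_0$ we have $\Re(\bar Z'v)\le-c$, while $-\Re(\bar Z'y)\le|Z'|^2+Cc_0$. This gives \eqref{e:drift}. If $\sm(A)$ exceeds a large constant, then $|Z'|$ is large and $|v|\le C$ by \eqref{e:w2}, so \eqref{e:drift} holds again. In the remaining range, it follows from \eqref{e:row} and \eqref{e:mono}.

By exchangeability, $\E|Z|^{2r}=\E[|Z|^{2r-2}\bar Z((-\iu G_{11})^a-y)]$. Replacing $Z$ by $Z'$ on the right costs at most $C_r\omega^\alpha\E[(|Z|+\omega^\alpha)^{2r-2}(1+|G_{11}|^a)]$. By exchangeability again, $|G_{11}|^a$ may be replaced here by $\sm(G)\le C(1+|Z|)$. Now \eqref{e:drift} and Young's inequality give $\E|Z|^{2r}\le(1-c/2)\E|Z|^{2r}+C_r\omega^{cr}$.
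\end{proof}

\begin{proof}[Proof of Lemma \ref{l:count}]
Take the closed case, let $c_0\le\frac12\min|y|$, and set $\mathcal D=\E[\Im G_{11}\mid A]$. Let $T\eta\in[C/N,1]$. By \eqref{e:w1}, we have $\mathcal D\le CT$ whenever the minor satisfies $\sm\ge c_0$ at $E+\iu T\eta$. This fails with probability at most $C_r(NT\eta)^{-r}$, for any $r$. Since always $\mathcal D\le N$, we obtain
\begin{equation}\label{e:D}
\E\mathcal D^2\le C,\qquad\E[\Im G_{11};\sm(A)<c_0]\le C(N\eta)^{-2}.
\end{equation}
Let $\mathsf r=\langle\Im G_{jj}\rangle$. By \eqref{e:schur} and \eqref{e:ward}, $|\mathsf r-\langle\Im A_j\rangle|\le1$. Hence $\E\mathsf r^2=\E[\mathsf r\Im G_{11}]\le\E[\mathcal D(\mathsf r+2)]$, so $\E\mathsf r^2\le C$. As $\mathcal N\le2N\eta\mathsf r$, the first claim follows.

Next take $\eta=N^{-c_1/4}$. By \eqref{e:row} with $s=1$, we have $\E\Im G_{11}\ge\Re\varphi_1(E,y(E))-o(1)$. The main term is $\pi$ times the density of $X_E$ at $0$, so it is at least $c$. Integrate over $E\in I$. By the first claim, the eigenvalues outside $I$ contribute $O(\eta\log N)$. So the expected number of eigenvalues in $I$ is at least $cN|I|$ when $|I|\ge\eta^{1/2}$. Finally, changing one row changes the number of eigenvalues in any interval by at most $4$. By Azuma's inequality, this number is within $N^{2/3}$ of its mean with overwhelming probability.
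\end{proof}

\begin{proof}[Proof of Proposition \ref{p:local}(1) in the open case]
Let $\Pi$ be the spectral projection of $H$ on $[E-N^{-1/2},E+N^{-1/2}]$. By the preceding proof, its rank is at most $N^{3/4}$ with overwhelming probability. Condition on such an $H$, fix $j$, and put $\psi=Ge_j/\sqrt{\Im G_{jj}}$. By \eqref{e:ward},
\[
\|\psi\|^2\le N,\qquad\eta'\sum_{l\in\cM}|\psi_l|^2\le1,\qquad\|\bfeta\psi\|^2\le2\eta'.
\]
Since $(H-E-\iu\bfeta)\psi$ is a multiple of $e_j$, the vector $\psi$ is within distance $\sqrt{2N\eta'}\le N^{1/10}$ of the space $\operatorname{Ran}\Pi+\mathbb C(H-E)^{-1}(1-\Pi)e_j$. This space does not depend on $\cM$. Its ball of radius $\sqrt N$ has a $1$-net of cardinality $\exp(CN^{3/4}\log N)$. By Chernoff's bound, with overwhelming probability $|\cM|\le2N\mathfrak p$, and every $v$ in the net satisfies
\[
\sum_{l\in\cM}\min\{|v_l|,1\}\ge\frac{\mathfrak p}2\sum_l\min\{|v_l|,1\}-N^{4/5}.
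\]
Passing to $\psi$ changes each sum by at most $2N^{3/5}$. Since $\sum_{\cM}|\psi_l|\le(2N\mathfrak p/\eta')^{1/2}$, we get $\langle\min\{|\psi_l|,1\}\rangle\le CN^{-\vartheta/2}$. Together with $\langle|\psi_l|^2\rangle\le1$, this gives $\langle|\psi_l|\rangle\le CN^{-\vartheta/4}$. By interlacing, the same proof applies to $A$.
\end{proof}

\section{Transfer Operator}

In this section we compute eigenfunctions of the transfer operator, construct a positive test function, and study the Markov chain that it defines. Let $F$ be a function on $\bbH$ with $F(rg)=r^aF(g)$ for $r>0$. Set
\begin{equation}\label{e:L}
\cL F(g)=\int\E F\Big(\frac{-1}{X_E+\xi g}\Big)\nu(d\xi)=|g|^a\sum_{\varsigma=\pm1}p_\varsigma\int F\Big(\frac{-1}{\varsigma+\rho g/|g|}\Big)\nu(d\rho).
\end{equation}
The second form comes from the substitution $\xi=\rho|X_E|/|g|$. It shows that $X_E$ enters only through $p_\pm$. We use the coordinate $t(g)=\operatorname{arsinh}(\Re g/\Im g)$, so that $\sigma=1/\cosh t\in[e^{-|t|},2e^{-|t|}]$. For a function $\mu$ on $\mathbb R$ we write $[\mu](g)=|g|^a\sigma(g)^{1/2}\mu(t(g))$.

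\subsection{Eigenfunctions}\label{s:eigen}

\begin{lem}\label{l:eigen}
The following statements hold uniformly in $E$.
\begin{enumerate}
\item For fixed $\gamma\in(0,\frac12-a)$, the operator $\cL$ has an eigenfunction $\Theta_\gamma\asymp|g|^a\sigma^{1/2-\gamma}$ with eigenvalue in $[(1+c)\lambda_0,C]$.
\item For $k\le k_0$ there is a real function $\mu_k$ with $\cL[\mu_k]=\lambda_k[\mu_k]$ and
\[
\mu_k(t)=b_{\operatorname{sgn}t}\frac{\sin(k|t|)}k+O(1),\qquad|\mu_k'|+|\mu_k''|\le C,
\]
where $b_\pm\asymp1$ do not depend on $k$. As $k\to0$, we have $\mu_k\to\mu_0$ locally in $C^2$.
\item We have $\mu_0\asymp1+|t|$. The function $U_0(w)=(\Im w)^{-3/4}[\mu_0](-1/w)$ satisfies $(\Im w)^2\Delta U_0\ge U_0/4$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemmas \ref{l:eigen} and \ref{l:lambda}]
Let $P(g,x)=\Im g/|g-x|^2$. For $a<\Re\beta<1-a$, define
\[
\Phi_\beta^\pm(g)=\int_0^\infty P(g,\pm x)^\beta x^{a+\beta-1}dx,\qquad\text{so that}\qquad\Phi^\pm_\beta(-1/w)=\int_0^\infty P(w,\mp x)^\beta x^{\beta-a-1}dx.
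\]
For real $x\ne X$ we have $\int P(X+\xi g,x)^\beta\nu(d\xi)=a|x-X|^{-a-\beta}\Phi_\beta^{\operatorname{sgn}(x-X)}(g)$. Integrating over $x$ gives $\cL\Phi_\beta^\varsigma=\sum_{\varsigma'}M_{\varsigma\varsigma'}\Phi_\beta^{\varsigma'}$, where
\[
M=a\begin{pmatrix}B_0p_-&B_1p_++B_2p_-\\B_2p_++B_1p_-&B_0p_+\end{pmatrix}.
\]
The coefficients are the beta integrals $B_0=\mathrm B(\beta-a,1-a-\beta)$, $B_1=\mathrm B(\beta-a,\alpha)$, and $B_2=\mathrm B(1-a-\beta,\alpha)$. Put $K_\beta=a\Gamma(\beta-a)\Gamma(1-a-\beta)$. By the reflection formula,
\[
a(B_0,B_1,B_2)=\pi^{-1}\Gamma(\alpha)K_\beta\big(\sin\pi\alpha,\ \sin\pi(\beta+a),\ \sin\pi(\beta-a)\big).
\]
With \eqref{e:p}, this yields $\operatorname{tr}M=2K_\beta\sin(\pi a)\Re\ell$ and $\det M=K_\beta^2(\sin^2\pi a-\sin^2\pi\beta)|\ell|^2$.

For $\beta=\frac12+\iu k$, the matrix $M$ is Hermitian, and these formulas show that its larger eigenvalue is $\lambda_k$. The modulus of its off-diagonal entries is largest at $k=0$, while $B_0$ falls by at least $ck^2$ for small $k$. Hence $\kappa\ge c$. Lemma \ref{l:lambda} follows, since $\lambda_k$ is a smooth function of $(k^2,\ell)$.

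For $\beta=\frac12-\gamma$, the entries of $M$ are positive. By log-convexity and the symmetry $\beta\leftrightarrow1-\beta$, the number $B_0$ is strictly larger than at $\beta=\frac12$, and $M_{+-}M_{-+}$ is no smaller. Since $\Phi_\beta^\pm\asymp|g|^a\sigma^\beta$, the left Perron--Frobenius eigenvector gives the first part.

Return to $\beta=\frac12+\iu k$. Choose a left eigenvector $(c_+,c_-)$ for $\lambda_k$ that is smooth in $k$ and positive at $k=0$. Define $[\mu_k]=\Re(c_+\Phi_\beta^++c_-\Phi_\beta^-)$. If $|g|=1$ and $\Re g\ge0$, then $\Phi_\beta^-=O(\sigma^{1/2})$. Isolating the range $\sigma\le|x-\Re g|\le1/2$ gives
\[
\Phi_\beta^+=2\sigma^\beta\int_\sigma^1r^{-2\beta}dr+O(\sigma^{1/2})=\sigma^{1/2}\Big(\frac{2\sin(k|t|)}k+O(1)\Big).
\]
The case $\Re g\le0$ is symmetric, so the asymptotics hold with $b_\pm=2c_\pm(0)$. The equation $(\Im g)^2\Delta P^\beta=\beta(\beta-1)P^\beta$ becomes
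\[
\mu_k''+k^2\mu_k=(\tfrac14-a^2)\mu_k/\cosh^2t.
\]
This bounds $\mu_k''$. Interpolation, applied to the $O(1)$ remainder, then bounds $\mu_k'$. Finally, $U_0$ is a positive mixture of the functions $(\Im w)^{-1/4}|w-x|^{-1}$, whose logarithms have Laplacian $(\Im w)^{-2}/4$. This proves the third part.
\end{proof}

\subsection{A Positive Test Function}

\begin{lem}\label{l:test}
Let $L$ be large and $k=\pi/L$. There is a function $F=[\mu]$ with the following properties. Write $\Psi(w)=F(-1/w)$.
\begin{enumerate}
\item We have $\mu\asymp1+\min\{|t|,(L-|t|)_+\}$ and $|\mu'|+|\mu''|\le C$.
\item We have $|\cL F(g)-\lambda_kF(g)|\le Ce^{-(1/2-a)L}(\Im g)^a$.
\item The function $U(w)=(\Im w)^{-3/4}\Psi(w)$ is subharmonic, and $\Psi$ is concave in $\Im w$ on $\{\sigma(w)\le c\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a smooth $\chi_0:\mathbb R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. For a large constant $C_1$, set $\mu=C_1+(\mu_k-C_1)\chi_0((L-|t|)/C_1)$. For $|t|\ge C_1$ we have $\mu\ge cC_1$ and $|\mu'|+|\mu''|\le C$, with constants independent of $C_1$. Writing $Y=\Im w$, we have
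\begin{equation}\label{e:Psi}
\Psi(w)=Y^{1/2}|w|^{-1/2-a}\mu(-t(w)).
\end{equation}
In this region, therefore, $Y^2\partial_Y^2\Psi=(-\frac14+o(1))\Psi$ and $Y^2\Delta U=(\frac5{16}+o(1))U$ as $C_1\to\infty$. Fix $C_1$. For $|t|\le C_1$, the positivity of $\mu$ and of $\Delta U$ follows from Lemma \ref{l:eigen} once $L$ is large. This proves the first and third parts.

Fix $\beta\in(a,1/2)$. The difference $\mu-\mu_k$ vanishes for $|t|\le L-2C_1$ and is $O(1+||t|-L|)$. So $|F-[\mu_k]|\le Ce^{-L/2}|g|^a\min\{(e^L\sigma)^\beta,1\}$. Since $X_E$ has a bounded density and $a+\beta<1$, the image of the right side under $\cL$ is at most
\[
Ce^{-L/2}\int\min\{(e^L\xi\Im g)^\beta,1\}\,\nu(d\xi)\le Ce^{-L/2}(e^L\Im g)^a.
\]
This proves the second part.
\end{proof}

By the first part, the logarithms of $F$ and $\Psi$ at a point $w$ have derivatives $O(1/|w|)$ in $\Re w$ and $O(1/\Im w)$ in $\Im w$.

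\subsection{The Tilted Chain}\label{s:chain}

Define a Markov chain $(\hat g_n)_{n\ge1}$ on the unit half circle as follows. Given $\hat g_n$, sample $(\varsigma_{n+1},\rho_{n+1})$ from the probability measure
\[
\frac{p_\varsigma}{\cL F(\hat g_n)}\,F\Big(\frac{-1}{\varsigma+\rho\hat g_n}\Big)\,\nu(d\rho).
\]
Then set $g_{n+1}'=-1/(\varsigma_{n+1}+\rho_{n+1}\hat g_n)$ and $\hat g_{n+1}=g'_{n+1}/|g'_{n+1}|$. Write $d=L-|t|$ and $d_n=d(\hat g_n)$, and define $V$ by $\cL F=\lambda_k(1+V)F$. By Lemma \ref{l:test}, $|V|\le Ce^{-(1/2-a)d}/\mu$.

\begin{lem}\label{l:chain}
Fix $\gamma\in(0,\frac12-a)$ and a sufficiently large constant $d_*$. Let $\tau=\min\{n:d_n\le d_*\}$. If $L$ is large and $d_1\in[4d_*,5d_*]$, then with probability at least $c$,
\begin{equation}\label{e:good}
cL^3\le\tau\le CL^3,\qquad\sum_{n<\tau}e^{-\gamma d_n}(1+\rho_{n+1}^{-\gamma})\le C.
\end{equation}
\end{lem}

\begin{proof}
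Until the last sentence, constants do not depend on $d_*$. We call $\{d>d_*\}$ the interior. Let $\mathcal P$ be the transition operator. If $\cL\Phi=\lambda'\Phi$, then $\mathcal P(\Phi/F)=\frac{\lambda'}{\lambda_k(1+V)}\Phi/F$. We apply this to four functions.

First let $f_1=e^{-\gamma L/2}\Theta_{\gamma/2}/F\asymp e^{-\gamma d/2}/\mu$ and $f_2=e^{-\gamma L}\Theta_\gamma/F\asymp e^{-\gamma d}/\mu$. In the interior, $\mathcal Pf_1\ge(1+c)f_1$ and $\mathcal Pf_2\le Ce^{-\gamma d_*/2}f_1$. Everywhere, $f_1\le C(1+f_2)$. So for any time $T$, the quantity $\Sigma=\E\sum_{n<\tau\wedge T}f_1(\hat g_n)$ satisfies
\[
c\Sigma\le\E f_1(\hat g_{\tau\wedge T})\le C+C\,\E f_2(\hat g_{\tau\wedge T})\le C+Ce^{-\gamma d_*/2}\Sigma.
\]
For large $d_*$ we obtain $\Sigma\le C$. Consequently,
\[
\E f_2(\hat g_{\tau\wedge T})\le C,\qquad\E\sum_{n<\tau}e^{-\gamma d_n}\le C,\qquad\E\sum_{n<\tau}|V(\hat g_n)|\le Ce^{-cd_*}.
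\]
For $\rho\le1/2$, Lemma \ref{l:test} gives $F(-1/(\varsigma+\rho\hat g))\le C\rho^{1/2}\log(1/\rho)F(\hat g)$. Hence $\E[\rho_{n+1}^{-\gamma}\mid\hat g_n]\le C$ in the interior, and the sum in \eqref{e:good} has bounded mean.

Next let $f_0=[\mu_0]/F$, so that $c\le f_0\le C(L+f_2)$. In the interior, $\mathcal Pf_0-f_0\ge cL^{-2}-CL|V|$. Optional stopping gives $\E\tau\le CL^3$.

Finally let $f_3=[\mu_{k'}]/F$, where $k'=\pi/(L-2d_*)$. By Lemma \ref{l:eigen}, $f_3(\hat g_1)\ge c$, and $|f_3|\le C$ in the interior. Moreover, $f_3\le0$ for $-L/2\le d\le d_*$, and $f_3\le Ce^{-cL}f_2$ for $d\le-L/2$. In the interior, $|\mathcal Pf_3-f_3|\le C(d_*L^{-3}+|V|)$. Therefore
\[
c-Cd_*L^{-3}T-Ce^{-cd_*}\le\E f_3(\hat g_{\tau\wedge T})\le C\,\P(\tau>T)+Ce^{-cL}.
\]
Thus $\P(\tau>cL^3/d_*)\ge c$, and Markov's inequality completes the proof.
\end{proof}

\section{Localization}\label{s:loc}

In this section we prove Proposition \ref{p:loc}, and we adopt its setting. Let $L=\log(1/\eta)-1$ and $k=\pi/L$, and take $F,\Psi,U$ from Lemma \ref{l:test}. Since $k(E)\le\pi/(L+1)<k_0$, Lemma \ref{l:lambda} gives
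\begin{equation}\label{e:sub}
\lambda_k\le1-cL^{-3}.
\end{equation}
Let $\mathscr E$ be the event that $A=G^{(1)}$ is $\zeta$-flat and $|\sy(A)-y(z)|\le\zeta$, where $\zeta=N^{-c}$. For small $c$ it has overwhelming probability, by Proposition \ref{p:local}. Recall $W$ from \eqref{e:schur}, and set
\[
\bar F=\langle F(A_j)\rangle,\qquad W_{\rm d}=E+\iu\eta_1+\sum_{j\ge2}h_j^2A_j.
\]
The proposition follows from two lemmas, in which expectations are conditional on an environment in $\mathscr E$.

\begin{lem}\label{l:diag}
We have $\E\Psi(W)\le(1+N^{-c})\E\Psi(W_{\rm d})+N^{-c}\bar F+C\eta^{1/2}$.
\end{lem}

\begin{lem}\label{l:gain}
We have $\E\Psi(W_{\rm d})\le(1+C\eta+N^{-c})\lambda_k\bar F+C\eta^{1/2-a}\cJ^a-c\cJ^{1/2}+C\eta^{1/2}$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{p:loc}]
Condition on an environment in $\mathscr E$, and fix $j\ge2$. By \eqref{e:sum}, flatness, and Jensen's inequality,
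\begin{equation}\label{e:Ah}
\P\Big(\sum_l\hat h_l|A_{jl}|\ge\sqrt{\zeta\Im A_j}\Big)\le C\zeta^a.
\end{equation}
Also $\P(|W|\le\zeta^{1/2})\le C\zeta^{1/2}$. So by \eqref{e:schur}, $|G_{jj}-A_j|\le\zeta^{1/2}\Im A_j$ with conditional probability $1-N^{-c}$. In that case $F(G_{jj})\ge(1-N^{-c})F(A_j)$. Exchangeability now gives, for the full expectations,
\[
\E\Psi(W)=\E F(G_{jj})\ge(1-N^{-c})\E[\bar F;\mathscr E].
\]
Combine this with the two lemmas; the event $\mathscr E^c$ is negligible. Since $C\eta+N^{-c}$ is much smaller than $L^{-3}$, the bound \eqref{e:sub} lets us discard the terms containing $\bar F$. Young's inequality then gives $\E\cJ^{1/2}\le C\eta^{1/2}$.

Now condition on $1\notin\cM$, so that $G_{11}=\tilde G_1$. We have $\Im G_{11}\le\min\{(\eta+\hat Y)|W|^{-2},|W|^{-1}\}$. On $\mathscr E$, the second bound in \eqref{e:w2} gives $\E[(\Im G_{11})^s\mid A,\cF]\le CD(\eta+\hat Y)^{1-s}$. Since $1-s<a$, H\"older's inequality and \eqref{e:up} give $\E[(\Im G_{11})^s\mid A]\le C(\eta+\cJ)^{1-s}$. The proposition follows.
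\end{proof}

In the next two proofs we use that $\mathfrak p(\eta')^{1/2}\log N\le N^{-1/2}\le\eta^{1/2}$.

\begin{proof}[Proof of Lemma \ref{l:diag}]
Let $\omega=\zeta^{1/12}$ and $\mathscr G=\{\mathsf O\le\omega^3,\ |W_{\rm d}|\ge\omega\}$. This event does not depend on the signs of the $h_j$, and on it $|W-W_{\rm d}|\le\omega^3$. If $\Im W_{\rm d}\ge\omega^2$, it follows that $\Psi(W)\le(1+C\omega)\Psi(W_{\rm d})$. Otherwise, $\Psi(W)\le(1+C\omega)\Psi(\Re W_{\rm d}+\iu\Im W)$, and the last point has $\sigma\le C\omega$. The average of $\Im W$ over the signs is $\Im W_{\rm d}$, so concavity applies. In both cases we obtain
\[
\E[\Psi(W);\mathscr G]\le(1+C\omega)\E\Psi(W_{\rm d}).
\]

On $\mathscr G^c$ we use the bound
\[
\Psi(W)\le CL\Big(\eta_1^{1/2}+\sum_j\hat x_j\sigma_j^{1/2}\Big)|W|^{-1/2-a},
\]
which follows from \eqref{e:Psi}. Condition on $\eta_1$. If $\hat x_j\le\zeta^{-1/8}$, then $\P(\mathscr G^c\mid\hat h_j)\le N^{-c}$. Indeed, \eqref{e:Ah} controls the terms of $\mathsf O$ that contain $j$, Lemma \ref{l:row} controls the others, and Lemma \ref{l:wegner} applies to the diagonal part of $A$. By the first bound in \eqref{e:w2} and H\"older's inequality with an exponent close to $1$,
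\[
\E\big[|W|^{-1/2-a}\one_{\mathscr G^c}\mid\hat h_j\big]\le N^{-c}(1+\hat x_j)^{3a/2-1}.
\]
For $\hat x_j>\zeta^{-1/8}$, the same bound follows directly from \eqref{e:w2}. By \eqref{e:tail}, $\E[\hat x_j(1+\hat x_j)^{3a/2-1}]\le C|A_j|^a/N$. As $|A_j|^a\sigma_j^{1/2}\le CF(A_j)$ and $L\le\log N$, we conclude that $\E[\Psi(W);\mathscr G^c]\le N^{-c}(\bar F+\E\eta_1^{1/2})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:gain}]
Write $W_{\rm d}=E+\sum_{j\ge1}w_j$, where $w_1=\iu\eta_1$ and $w_j=h_j^2A_j$ for $j\ge2$. With $Y_j=\Im w_j$, we have
\[
\Psi(W_{\rm d})=\sum_jY_j^{3/4}U(W_{\rm d})-\mathsf g,\qquad\mathsf g=\Big(\sum_jY_j^{3/4}-\Big(\sum_jY_j\Big)^{3/4}\Big)U(W_{\rm d})\ge0.
\]
Suppose $\cJ\ge\eta$. By \eqref{e:up} and \eqref{e:low}, with probability at least $1/2$, two of the $Y_j$ exceed $c\cJ$, while $\Im W_{\rm d}\le C\cJ$ and $|W_{\rm d}|\le C$. On this event $\mathsf g\ge c\cJ^{1/2}$. So in all cases $\E\mathsf g\ge c\cJ^{1/2}-C\eta^{1/2}$.

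Let $\mathsf C$ be an independent standard Cauchy variable, and put $X_j=\Re(W_{\rm d}-w_j)+\mathsf C\Im(W_{\rm d}-w_j)$. This is independent of $w_j$. The function $U(\cdot+w_j)$ is bounded and subharmonic on $\overline\bbH$, so it lies below the Poisson integral of its boundary values. Thus
\[
\E[Y_j^{3/4}U(W_{\rm d})]\le\E\Psi(X_j+w_j).
\]
By harmonicity, $\E(-\iu(X_j+w))^{-s}=\E(-\iu(W_{\rm d}-w_j+w))^{-s}$ for $w\in\bbH$ and $s\in(0,1)$. Lemma \ref{l:wegner} therefore gives $\sup_w\E|X_j+w|^{-s}\le C_s$. Letting $w\to0$, and using \eqref{e:row} and \eqref{e:p}, we also get
\[
\E[|X_j|^{-\alpha};\pm X_j>0]=p_\pm+O(\eta+N^{-c}).
\]
For $j\ge2$, it now follows from \eqref{e:nu} and \eqref{e:L} that
\[
N\,\E\Psi(X_j+w_j)\le(1+C\eta+N^{-c})\cL F(A_j)+CL\int_0^{N^{-2}}(\xi\Im A_j)^{1/2}\nu(d\xi).
\]
The last term is at most $N^{-c}F(A_j)$, because $|A_j|\le N$. For $j=1$, note that $\mu\le C(1+\log_+(1/|w|))$ in \eqref{e:Psi} when $\Im w=\eta$, and that always $\mu\le CL$. Hence $\E\Psi(X_1+\iu\eta_1)\le C\eta^{1/2}$. Summing over $j$ and applying Lemma \ref{l:test}(2) completes the proof.
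\end{proof}

\section{Delocalization}\label{s:deloc}

In this section we take the closed case, with $\Lambda<\infty$. Proposition \ref{p:deloc} is a consequence of the following bound for $A=G^{(1)}$, which is proved in Section \ref{s:paths}.

\begin{prop}\label{p:J}
For $t\in(0,1)$ we have $\P(\eta+\cJ\le t/\Lambda)\le Ct^c$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{p:deloc}]
By \eqref{e:D}, we may assume that $t$ is small and $N\eta$ is large, and restrict to $\sm(A)\ge c_0$. The event in question forces $\Im W\le r$, where $r=t/\Lambda$; so we may assume $r\ge\eta$. By Proposition \ref{p:J}, $\cJ\ge t^{-1/2}r/2$ with probability $1-Ct^c$. Then \eqref{e:low} gives $\max_j\hat h_j^2\Im A_j\ge t^{-1/4}r$, outside an event of probability $Ct^c+CN^{-4}$. Now apply \eqref{e:w1} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Resonant Rows}

Let $\delta\ge\eta$ be small. For a small constant $c_2>0$, define
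\[
\mathscr E_\delta=\big\{\delta/2<\eta+\cJ\le\delta,\ |\sy(A)-y(E)|\le\delta^{c_2}\big\}.
\]
Apply Proposition \ref{p:local} at $E+\iu\delta^{-1/2}\eta$, and then \eqref{e:compare}. This shows that
\begin{equation}\label{e:Edelta}
\P(\delta/2<\eta+\cJ\le\delta)\le\P(\mathscr E_\delta)+C\delta.
\end{equation}
An environment in $\mathscr E_\delta$ is $1$-flat and $C\delta^a$-regular. Fix one, and add an independent \emph{row} $(h,H_{00})$. Put $W=z-H_{00}+h^{\mathsf T}Ah=X+\iu Y$ and $\bar Y=\eta+\hat Y\ge Y$. Let
\[
\mathscr R_\pm=\{\pm X\ge\delta^{1/4},\ \bar Y\le\delta^{1/2}\}.
\]
By \eqref{e:up}, \eqref{e:w2}, and \eqref{e:row}, for each $s\in(0,1)$ we have
\begin{equation}\label{e:R}
\P(\mathscr R_+\cup\mathscr R_-)\ge1-C\delta^c,\qquad\E[|X|^{-s};\mathscr R_\pm]\le C_s,\qquad\E[|X|^{-\alpha};\mathscr R_\pm]=p_\pm+O(\delta^c).
\end{equation}
The next lemma moves $X$ close to zero while preserving other features of the row.

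\begin{lem}\label{l:plant}
Let $\psi$ be a convex function of $h$. Let $\chi\ge0$ be a subadditive function of $h$ with $\E\chi\le1$ and $\chi(\theta h)\le\chi(h)$ for $|\theta|\le1$. If $C\le S\le\delta^{-1/20}$, then for every $t$ and every interval $I\subset[-\frac1{2S},\frac1{2S}]$,
\[
\P(X\in I,\ \psi\ge t,\ \bar Y\le CS\delta,\ \chi\le CS)\ge cS^{-3}|I|\big(\P(\psi\ge t)-CS^{-c}\big).
\]
\end{lem}

\begin{proof}
By \eqref{e:up}, \eqref{e:w2}, and Lemma \ref{l:row}, the event
\[
\mathscr G=\Big\{\psi\ge t,\ S^{-1}\le|X|\le S,\ \bar Y\le S\delta,\ \chi\le S,\ \sum_j\hat x_j\le S\Big\}
\]
has probability at least $\P(\psi\ge t)-CS^{-c}$. Put $e_j'=|A_j|^{-1/2}e_j$. For a row in $\mathscr G$, let $J$ be the set of indices with
\[
X\Re A_j<0,\quad|A_j|\ge C_2^{-1},\quad\sigma_j\le C_2\delta,\quad|h^{\mathsf T}Ae_j'|\le C_2\sqrt{S\delta},\quad\chi(e_j')\le C_2,\quad\hat x_j\le S^{-1}.
\]
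We claim that $J$ has weight at least $c$ if $C_2$ is large. The indices with $\sigma_j>T\delta$ have weight at most $T^{-a}$. By \eqref{e:p}, those with $\pm\Re A_j>0$ therefore have weight $a_\pm+O(\delta^c)$. It remains to see that the last five conditions exclude little weight. This is now clear for the second and third. For the fourth, flatness gives $\langle|(Ah)_j|\rangle\le\sqrt{S\delta}$, and Markov's inequality applies. The sixth excludes at most $S^2\le N^{1/10}$ indices.

For the fifth, suppose some $j$ has $\chi(e_j')>C_2$ and $|h_j||A_j|^{1/2}\ge1$. Reversing the sign of the first such $h_j$ preserves the law of the row, and the two values of $\chi$ sum to at least $C_2$. So this event has probability at most $2/C_2$. By \eqref{e:tail}, the indices with $\chi(e_j')>C_2$ have weight $O(1/C_2)$. The claim follows.

Fix $j\in J$. Replacing $h$ by $h+ue_j'$ turns $X$ into $X+2u\Re(h^{\mathsf T}Ae_j')+u^2\Re A_j/|A_j|$. The linear coefficient is much smaller than $S^{-1/2}$. So each of the half lines $\pm u>0$ contains an interval of length $c|I|S^{-1/2}$ on which this expression lies in $I$ and $|u|\asymp|X|^{1/2}$. By convexity, $\psi\ge t$ on one of the two intervals. There the new row lies in the event of the lemma, and also satisfies
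\begin{equation}\label{e:mult}
\hat x_j\ge cS^{-1/2},\qquad\sum_l\hat x_l\le CS.
\end{equation}
By \eqref{e:nu}, resampling $h_j$ produces such a row with probability at least $cS^{-3/2}|I||A_j|^a/N$. Resampling preserves the law of the row, and any row satisfies \eqref{e:mult} for at most $CS^{3/2}$ indices $j$. Summing over $j$ proves the lemma.
\end{proof}

\begin{lem}\label{l:off}
There is $\gamma_0\in(0,a)$ such that, with $\phi(b)=\min\{|b|/\delta,\delta^{-1/2}\}^{\gamma_0}$, two independent rows $h,h'$ satisfy $\E[\phi(h^{\mathsf T}Ah');\mathscr E_\delta]\le C$. Here the expectation includes the environment.
\end{lem}

\begin{proof}
Add the two rows to the minor as new indices $0$ and $0'$. Let $G$ be the resolvent of the resulting matrix, and put $b=h^{\mathsf T}Ah'-H_{00'}$. The block of $G$ on $\{0,0'\}$ is $-\mathbf W^{-1}$, where $\mathbf W=\left(\begin{smallmatrix}W&b\\b&W'\end{smallmatrix}\right)$. Its second column $v$ is proportional to $(-b,W)$, and $\Im G_{0'0'}=v^*(\Im\mathbf W)v\le2Y|v_1|^2+2Y'|v_2|^2$. Hence
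\[
Z:=\frac{|b|^2}{Y|b|^2+Y'|W|^2}\le\frac{2|G_{00'}|^2}{\Im G_{0'0'}}.
\]
By \eqref{e:ward} and exchangeability, $\E Z\le2/(N\eta)\le2$.

Let $C\le T\le\delta^{-1/2}$ and $S=T^{1/10}$. Condition on an environment in $\mathscr E_\delta$, on $H_{00'}$, and on a second row with $Y'\le S\delta$. Apply Lemma \ref{l:plant} with $\psi=|b|$, $t=T\delta$, $\chi=0$, and $I=[-T\delta,T\delta]$. On the event there, $|W|\le C|b|$, so $Z\ge c/(S\delta)$. Since $\P(Y'>S\delta\mid A)\le CS^{-a}$, we obtain
\[
2\ge cTS^{-4}\big(\P(\mathscr E_\delta,\ |b|\ge T\delta)-CS^{-c}\big).
\]
Thus $\P(\mathscr E_\delta,|b|\ge T\delta)\le CT^{-c}$. Also $\P(|H_{00'}|\ge T\delta)\le CT^{-\alpha}$, as $\delta\ge1/N$. The lemma follows.
\end{proof}

\subsection{Attaching a Path}

Enlarge the minor by $Q+1$ new indices, which we label $0,1,\dots,Q$. Let $h_u$ be the row joining $u$ to the environment, with the associated quantities $X_u$ and $\bar Y_u$. Fix $1\le n\le Q$. We regard $0,\dots,n$ as a path, with $\xi_u=H_{u-1,u}^2$. The indices $u>n$ serve only to make the dimension independent of $n$. Define
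\[
W_0=z-H_{00}+h_0^{\mathsf T}Ah_0,\qquad g_u=-1/W_u,\qquad W_u=X_u+\xi_ug_{u-1}\quad(1\le u\le n).
\]
Let $Y_u=\Im W_u$ for $u\le n$, and $Y_u=|X_u|$ for $u>n$. For $u\ge1$ and $v\neq u$, set $\Delta_{uu}=\bar Y_u$ and
\[
\Delta_{uv}=|h_u^{\mathsf T}Ah_v|+\max_j|h_{uj}(Ah_v)_j|+|H_{uv}|,
\]
where the last term is omitted if $uv$ is an edge of the path. Consider the condition
\begin{equation}\label{e:star}
\sum_{u=1}^Q\sum_{v=0}^Q\frac{\Delta_{uv}}{\sqrt{Y_uY_v}}\le\frac1{200}.
\end{equation}

\begin{lem}\label{l:path}
Assume \eqref{e:star}. For $0\le m\le n$, let $G^m$ be the resolvent with the indices $m+1,\dots,n$ removed. Then $|G^m_{mm}-g_m|\le\Im g_m/99$. If $m<n$, then $j=m$ is the unique maximizer of $H_{m+1,j}^2\Im G^m_{jj}$ over all remaining indices.
\end{lem}

\begin{proof}
Let $\mathbf J$ be the matrix on the remaining new indices with diagonal entries $W_0$ and $X_u$, and with entries $-H_{u-1,u}$ on the path edges. The block of $G^m$ on these indices is $-(\mathbf J+\mathbf E)^{-1}$, where $\sum_{u,v}|\mathbf E_{uv}|/\sqrt{Y_uY_v}\le1/100$.

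Let $u\le v\le m$. The number $1/\mathbf J^{-1}_{vv}$ differs from $W_v$ by a real number, so $|\mathbf J^{-1}_{vv}|\le1/Y_v$. Since $Y_{w+1}=\xi_{w+1}|g_w|^2Y_w$, the product formula for a tridiagonal inverse gives
\[
|\mathbf J^{-1}_{uv}|^2=|\mathbf J^{-1}_{vv}|^2\prod_{w=u}^{v-1}\xi_{w+1}|g_w|^2=|\mathbf J^{-1}_{vv}|^2\,\frac{Y_v}{Y_u}.
\]
Thus $|\mathbf J^{-1}_{uv}|^2\le1/(Y_uY_v)$ and $|\mathbf J^{-1}_{um}|^2\le\Im g_m/Y_u$ for all remaining $u,v$. As $\mathbf J^{-1}_{mm}=-g_m$, the Neumann series gives the first claim, and also $|G^m_{vv}|\le2/Y_v$.

It follows that $H_{m+1,m}^2\Im G^m_{mm}\ge\frac{98}{99}Y_{m+1}$. For any other remaining new index $v$, the corresponding quantity is at most $2\Delta_{m+1,v}^2/Y_v\le Y_{m+1}/100$. For $j$ in the environment, we have $G^me_j=Ae_j-\sum_v(Ah_v)_jG^me_v$. Taking norms and using \eqref{e:ward},
\[
|h_{m+1,j}|\sqrt{\Im G^m_{jj}}\le\sqrt{\Delta_{m+1,m+1}}+\sum_{v\neq m+1}\Delta_{m+1,v}\sqrt{2/Y_v}\le\sqrt{Y_{m+1}}/10.\qedhere
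\]
\end{proof}

\subsection{Counting Paths}\label{s:paths}

We use L\'evy's inequality: independent symmetric random vectors satisfy $\P(\max_j\|Z_j\|>t)\le2\P(\|\sum_jZ_j\|>t)$.

\begin{proof}[Proof of Proposition \ref{p:J}]
By \eqref{e:Edelta} and a dyadic decomposition, it suffices to prove that $\P(\mathscr E_\delta)\le C(\delta\Lambda)^c$ when $\delta\Lambda$ is small.

\emph{Step 1: Parameters.} Fix $\gamma\in(0,\frac12-a)$ with $\alpha+\gamma<1-2\gamma/\gamma_0$, and take $d_*$ from Lemma \ref{l:chain}. Let $R=(\delta\Lambda)^{-c_3}$, where $c_3\le1/4$ is chosen in Step 5; note that $R\le\delta^{-1/4}$. Let $\mathscr E'_\delta\subset\mathscr E_\delta$ be the event that $\E[\phi(h^{\mathsf T}Ah')\mid A]\le R^{\gamma/2}$. By Lemma \ref{l:off}, $\P(\mathscr E_\delta\setminus\mathscr E_\delta')\le CR^{-\gamma/2}$.

Fix an environment in $\mathscr E_\delta'$, and put $\chi(h)=R^{-\gamma/2}\E_{h'}\phi(h^{\mathsf T}Ah')$. We have $\P(Y\ge c\delta)\ge c$. This is trivial if $\eta\ge\delta/4$, and otherwise follows from \eqref{e:low} and L\'evy's inequality. Apply Lemma \ref{l:plant} with $\psi=Y$ and a large constant $S$. It shows that the event
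\[
\mathscr R_0=\{R^{-1}\le X_0\le2R^{-1},\ c\delta\le Y_0\le C\delta,\ \chi(h_0)\le C\}
\]
has probability at least $c/R$. On it, $\Re g_0<0$, $|g_0|\ge1$, and $\sigma(g_0)\asymp R\delta$. Define $L$ by $e^{-L}=CR\delta$, with $C$ such that $ce^{-L}\le\sigma(g_0)\le e^{-L}/2$ on $\mathscr R_0$. Then $L\asymp\log(1/\delta)$ and $L-\log\Lambda\ge\frac12\log(1/(\delta\Lambda))$. With $k=\pi/L$, Lemma \ref{l:lambda} gives
\begin{equation}\label{e:super}
\lambda_k\ge1+cL^{-3}\log(1/(\delta\Lambda)).
\end{equation}
Let $Q=\lceil CL^3\rceil$, with $C$ as in \eqref{e:good}.

\emph{Step 2: The event for one path.} For $1\le u\le n$, put $\varsigma_u=\operatorname{sgn}X_u$, $\rho_u=\xi_u|g_{u-1}|/|X_u|$, and $\hat g_u=g_u/|g_u|$; define $\hat g_0$ likewise. In the notation of Section \ref{s:chain},
\[
g_u=g_u'/|X_u|,\qquad Y_u=|X_u|\rho_u\sigma(g_{u-1}).
\]
If $\varsigma_1=1$, then $\sigma(g_1)=\rho_1\sigma(g_0)/|1+\rho_1\hat g_0|$, and $\hat g_0=-1+O(e^{-L})$ on $\mathscr R_0$. So there is an interval $I_0\subset[1/2,1]$, depending on $g_0$ and of length at least $c$, such that $d_1\in[4d_*,5d_*]$ for $\rho_1\in I_0$. Let $\mathscr P_n$ be the event that the following conditions hold.
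\begin{enumerate}
\item The environment is in $\mathscr E_\delta'$, row $0$ is in $\mathscr R_0$, and every other new row is in $\mathscr R_+\cup\mathscr R_-$.
\item We have $\varsigma_1=1$, $\rho_1\in I_0$, $\tau=n$, and \eqref{e:good}.
\item The bound \eqref{e:star} holds.
\end{enumerate}

\emph{Step 3: Uniqueness of the path.} Explore the enlarged matrix from a starting index as follows. Remove the current index $v$, and move to the remaining index $j$ that maximizes $H_{vj}^2\Im G_{jj}$, where $G$ is the resolvent of what remains. Stop if $\sigma(G_{jj})\le e^{-L}$, and otherwise repeat. In case of a tie, abandon the exploration. By Lemma \ref{l:path}, on $\mathscr P_n$ the exploration from $n$ visits $n-1,\dots,0$ and stops at $0$. Moreover, the diagonal resolvent entry at $n$ has modulus at least $|g_n|/2$.

From a given start there are at least $N^n$ possible sequences of $n$ moves, and distinct sequences are disjoint outcomes. The enlarged matrix is a bounded multiple of a L\'evy matrix of dimension $N+Q$. By Proposition \ref{p:local} and the comparison preceding it, its diagonal resolvent entries have bounded $a$-th moments. Exchangeability therefore gives
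\begin{equation}\label{e:unique}
\sum_{n=1}^QN^n\,\E[|g_n|^a;\mathscr P_n]\le C.
\end{equation}

\emph{Step 4: Change of measure.} On $\mathscr P_n$, the bound \eqref{e:star} gives $Y_u\ge\eta$, so $\xi_u\ge Y_uY_{u-1}\ge N^{-2}$. By \eqref{e:nu}, we may replace $N^n$ times the law of $(\xi_1,\dots,\xi_n)$ by $\nu^{\otimes n}$, losing a factor of at most $2$. Changing variables,
\[
|g_n|^a\prod_{u=1}^n\nu(d\xi_u)=|g_0|^a\prod_{u=1}^n|X_u|^{-\alpha}|g_u'|^a\,\nu(d\rho_u).
\]
Let $\tilde\P$ be the law under which the rows $u\ge1$, and the entries $H_{uv}$ off the path, are independent and distributed as follows. A row $u\le n$ has law proportional to $|X_u|^{-\alpha}\one_{\mathscr R_{\varsigma_u}}\,d\P$. A row $u>n$ is conditioned on $\mathscr R_+\cup\mathscr R_-$. The entries $H_{uv}$ keep their law. By \eqref{e:R}, the normalizing constant is $(1+O(Q\delta^c))\prod_{u\le n}p_{\varsigma_u}$.

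Given $\hat g_1$, the measure $\prod_{u=2}^np_{\varsigma_u}|g_u'|^a\nu(d\rho_u)$ has density
\[
\frac{F(\hat g_1)}{F(\hat g_n)}\prod_{u=1}^{n-1}\lambda_k\big(1+V(\hat g_u)\big)
\]
with respect to the law of the tilted chain. Under the second condition in Step 2, we have $F(\hat g_1)\ge ce^{-L/2}\ge cF(\hat g_n)$. We also have $\prod(1+V)\ge c$, since $|V|\le1/2$ before time $\tau$ and $\sum|V|\le C$. By \eqref{e:super}, the density is at least $c(\delta\Lambda)^{-c_4}$, where $c_4>0$ does not depend on $c_3$.

\emph{Step 5: Verification of \eqref{e:star}.} Fix the environment, row $0$, and a sequence $(\varsigma_u,\rho_u)$ that satisfy the conditions of Step 2. We show that \eqref{e:star} has $\tilde\P$-probability at least $1/2$. Under the original law of the remaining variables, $\E\phi(\Delta_{uv})\le CR^{\gamma/2}$. For $u=v$ this follows from \eqref{e:up}. For $u\neq v$ it follows from the definitions of $\mathscr E'_\delta$ and $\mathscr R_0$, L\'evy's inequality, and \eqref{e:tail}. Set
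\[
r_0=1,\qquad r_u=\Big(\frac{\delta}{\rho_u\sigma(g_{u-1})}\Big)^\gamma\quad(1\le u\le n),\qquad r_u=\delta^{3\gamma/4}\quad(u>n).
\]
By \eqref{e:good}, $\sum_{u\ge1}r_u\le CR^{-\gamma}$. H\"older's inequality, \eqref{e:R}, and the choice of $\gamma$ give
\[
\tilde\E\Big(\frac{\min\{\Delta_{uv},\delta^{1/2}\}}{\sqrt{Y_uY_v}}\Big)^{2\gamma}\le CR^{\gamma/2}r_ur_v,\qquad\tilde\P(\Delta_{uv}>\delta^{1/2})\le CR^{\gamma/2}\delta^\gamma.
\]
Since $2\gamma<1$, the bound \eqref{e:star} fails with probability at most $CR^{-\gamma/2}+CQ^2R^{\gamma/2}\delta^\gamma\le1/2$.

We now collect the factors. Row $0$ contributes $c/R$. The first step contributes a constant, and so does the event of Lemma \ref{l:chain}. Thus \eqref{e:unique} yields
\[
cR^{-1}(\delta\Lambda)^{-c_4}\,\P(\mathscr E'_\delta)\le C.
\]
Choosing $c_3=\min\{c_4/2,1/4\}$, we conclude that $\P(\mathscr E_\delta)\le C(\delta\Lambda)^c$.
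\end{proof}

\end{document}
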